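\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Mizohata-Takeuchi estimates in the plane: the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E$ be the extension operator of a compact $C^2$ plane curve with nowhere vanishing curvature and arc length measure $\sigma$. We prove that $\int |Ef(x)|^q w(x)dx \lesssim (\sup_T w(T)) \|f\|_{L^2(\sigma)}^q$ for every $q>3$ and every weight $w$, where $T$ runs over the strips of width 1. This was proved for $q>4$ by Shayya, and in a local form for $q \geq 18/5$ by Wu. The exponent 3 cannot be lowered in this class of curves. The estimate extends to curves of finite type and to some infinitely flat ones, including a $C^\infty$ convex curve on which it fails for every $q<3$.
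\end{abstract}

\maketitle

\section{Introduction}

To a finite Borel measure $\sigma$ on a curve $S \subset \R^2$ we attach the extension operator
\[
Ef(x)=\int e(x\cdot\xi) f(\xi)\,d\sigma(\xi), \qquad e(s)=e^{2\pi i s}.
\]
A {\it weight} is a measurable function $w:\R^2\to[0,\infty)$, a {\it 1-tube} is a closed infinite strip $T$ of width 1, and $w(T)$ is the integral of $w$ over $T$. This paper is about the exponents $q$ for which
\begin{equation}
\label{mt}
\int |Ef(x)|^q w(x)\,dx \lesssim \big(\sup_T w(T)\big) \|f\|_{L^2(\sigma)}^q
\end{equation}
holds for all $f\in L^2(\sigma)$ and all weights $w$. Since $\|Ef\|_\infty\lesssim\|f\|_{L^2(\sigma)}$, the estimate gets stronger as $q$ decreases.

The case $q=2$, with $\sigma$ arc length, is the Mizohata-Takeuchi conjecture. It holds for radial weights when $S$ is the circle (\cite{brv}, \cite{cs}), and for indicator weights of bounded complexity when $S$ is uniformly convex \cite{hwz}. In general it is false, as Cairo showed in \cite{cairo}. For $C^2$ curves with nowhere vanishing curvature, Carbery, Iliopoulou and Wang \cite{ciw} proved that
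\begin{equation}
\label{local}
\int_{|x|\leq R} |Ef(x)|^2 w(x)\,dx \leq C_\epsilon R^{1/3+\epsilon}\big(\sup_T w(T)\big) \|f\|_{L^2(\sigma)}^2 .
\end{equation}
Cairo and Zhang \cite{cz} found such curves for which the power $1/3$ is optimal (see also \cite{fenves}), and by \cite{six} some positive power is needed even for the circle.

For curves with nowhere vanishing curvature, Shayya \cite{shayya} proved (\ref{mt}) for $q>4$. Wu \cite{wu} reached $q\geq 18/5$, on balls of radius $R$ and with a factor $R^\epsilon$, and the recent paper \cite{shayya3} lists this as the best known exponent. Wu's proof goes through a broad estimate on one-dimensional sets, which has since been improved in \cite{zz}. The optimal broad estimate would correspond to $q=3$, but it is still a conjecture. We reach this exponent by a different route.

\begin{thm}
\label{main}
Suppose $S\subset\R^2$ is a compact $C^2$ curve with nowhere vanishing curvature, and $\sigma$ is arc length measure on $S$. Then {\rm (\ref{mt})} holds for every $q>3$.

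If instead $d\sigma=d\xi$ on the graph of a $C^2$ function $\gamma$ over an interval of length $\ell\leq1$, and $\kappa\leq\gamma''\leq2\kappa$ for some $\kappa>0$, then {\rm (\ref{mt})} holds for $q>3$ with constant $C_q\,\ell^{(q-2)/2}$, where $C_q$ depends only on $q$.
\end{thm}

The constant does not involve $\kappa$, so the curvature can be allowed to degenerate.

\begin{coro}
\label{flat}
Suppose $J_1,J_2,\ldots$ are disjoint intervals of length at most 1, and $\gamma$ is $C^2$ on each $J_k$ with $0<\kappa_k\leq|\gamma''|\leq2\kappa_k$ there. Let $d\sigma=a(\xi)d\xi$ on the graph of $\gamma$ over $\bigcup_k J_k$, where $a\geq0$ and
\[
\sum_k |J_k|^{1/3}\sup_{J_k}a<\infty .
\]
Then {\rm (\ref{mt})} holds for every $q>3$.
\end{coro}

\begin{proof}
Normalize $\sup_Tw(T)=1$ and let $f_k=f\chi_{J_k}$. Since $1-2/q>1/3$, Theorem \ref{main}, applied to $af_k$, gives $\|Ef_k\|_{L^q(w)}^2\lesssim|J_k|^{1/3}(\sup_{J_k}a)\|f_k\|_{L^2(\sigma)}^2$. Now use the triangle and Cauchy-Schwarz inequalities.
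\end{proof}

Splitting dyadically around the zeros of the curvature, we see that the corollary covers arc length on every smooth compact curve of finite type. Splitting according to the size of $\gamma''$, we see that it covers $d\sigma=\gamma''(\xi)^\eta d\xi$, for any $\eta>0$, whenever $\gamma''$ is continuous, non-negative and non-decreasing on $(0,c]$. With $\eta=1/2$ this includes the curves of \cite[Corollary 1.1]{shayya}, such as $(\xi,e^{-1/\xi^m})$, for which the known range was $q>4$.

Our second theorem says that 3 is the right exponent in both statements.

\begin{thm}
\label{sharp}
Each of the following classes contains a curve for which, with $\sigma$ arc length, {\rm (\ref{mt})} holds for every $q>3$ and fails for every $q<3$:
\begin{enumerate}
\item[(i)] compact $C^2$ curves with nowhere vanishing curvature;
\item[(ii)] compact convex $C^\infty$ curves whose curvature vanishes at only one point.
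\end{enumerate}
\end{thm}

By H\"older's inequality, (\ref{mt}) with $q\geq2$ implies (\ref{local}) with the factor $R^{1-2/q}$. So Theorem \ref{main} contains (\ref{local}), and gives a proof of it that uses no decoupling. For the same reason, the failure in (i) already follows from \cite{cz}. We give a short self-contained variant of the construction of that paper, which also yields (ii).

We do not decide the endpoint $q=3$. Nor do we find the critical exponent of a particular curve such as the circle; by Theorem \ref{main} and \cite{six}, it lies in $(2,3]$.

The next section explains why the decay of $\widehat\sigma$ cannot give Theorem \ref{main}, and what takes its place. Theorems \ref{main} and \ref{sharp} are proved in Sections 3 and 4.

\section{The motivation behind Theorem \ref{main}}

\subsection{What Fourier decay gives}

Let $v$ be a unit vector and $\sigma$ a finite measure on $\R^2$ with
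\begin{equation}
\label{decay}
|\widehat\sigma(x)|\lesssim(1+|x\cdot v|)^{-\delta}.
\end{equation}
For $0<\delta\leq1$, \cite[Theorem 1.2]{shayya} gives (\ref{mt}) for $q>2/\delta$, using only the tubes perpendicular to $v$. Curvature corresponds to $\delta=1/2$. Under this hypothesis one can gain the endpoint, and nothing more.

\begin{prop}
Suppose $0<\delta<1$. If {\rm (\ref{decay})} holds, then {\rm (\ref{mt})} holds for $q=2/\delta$, with the supremum restricted to tubes perpendicular to $v$. There is a measure that obeys {\rm (\ref{decay})} for every $v$, and for which {\rm (\ref{mt})} fails for all $q<2/\delta$.
\end{prop}

\begin{proof}
Let $q=2/\delta$ and $T_k=\{k\leq x\cdot v\leq k+1\}$, and assume $w(T_k)\leq1$ for all $k\in\Z$. For bounded $g$ with compact support, put $a_k=\int_{T_k}|g|w$. The discrete Hardy-Littlewood-Sobolev inequality and H\"older's inequality give
\[
\|\widehat{gw}\|_{L^2(\sigma)}^2\lesssim\sum_{j,k}\frac{a_ja_k}{(1+|j-k|)^{\delta}}\lesssim\|a\|_{\ell^{q'}}^2\leq\|g\|_{L^{q'}(w)}^2 ,
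\]
which is the dual form of (\ref{mt}).

Next let $d\sigma=|\xi|^{\delta-2}e^{-\pi|\xi|^2}d\xi$ on $\R^2$. Then $\widehat\sigma$ is the convolution of $|x|^{-\delta}$ with a Gaussian, so (\ref{decay}) holds. Testing (\ref{mt}) on $f=\chi_{B(0,1/(10R))}$ and $w=R^{-1}\chi_{B(0,R)}$ gives $R^{1-q\delta}\lesssim R^{-q\delta/2}$ for $R\geq1$, so $q\geq2/\delta$.
\end{proof}

On the circle, too, a single direction of tubes cannot give any $q<4$. To see this, let $f$ be the indicator of an arc of length $R^{-1/2}$, let $w$ be $R^{-1/2}$ times the indicator of the dual $R^{1/2}\times R$ rectangle, and use the tubes perpendicular to its long side. So we need both the geometry of $S$ and tubes in many directions.

\subsection{An $L^2$ estimate that involves the total mass}

From now on points of the plane are written $z=(x,t)$, and
\[
E_\gamma f(z)=\int e(x\xi+t\gamma(\xi))f(\xi)\,d\xi .
\]
For a finite Borel measure $\mu$ on $\R^2$, we let $\|\mu\|$ be its total mass, and
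\[
[\mu]=\sup_{a,b\in\R}\mu\big(\{(x,t):|x-a-bt|\leq1\}\big).
\]
Thus $[\mu]\leq2\sup_T\mu(T)$. A {\it slab of height $R$} is a set $\R\times[t_0,t_0+R]$. Let $\mathcal P$ be the class of $\phi\in C^2(\R)$ with $1\leq\phi''\leq2$. For $R\geq1$, let $D(R)$ be the least constant such that
\begin{equation}
\label{defD}
\int|E_\phi f|^2d\mu\leq D(R)\,\|\mu\|^{1/3}[\mu]^{2/3}\|f\|_2^2
\end{equation}
whenever $\phi\in\mathcal P$, $f$ is supported in an interval of length 1, and $\mu$ is supported in a slab of height $R$. Clearly $D$ is non-decreasing. Theorem \ref{main} will be deduced from the following estimate.

\begin{thm}
\label{mass}
For every $\epsilon>0$, we have $D(R)\leq C_\epsilon R^\epsilon$.
\end{thm}

\subsection{Strategy of the proof}

Suppose $[\mu]=\|f\|_2=1$ and $|E_\phi f|\sim\lambda$ on a set $Z$. For $z\in Z$, we follow the $L^2$ mass $m_\rho$ of the part of the wave that passes within distance $\rho$ of $z$. We stop at the first scale $r$ at which $m_r$ exceeds $\lambda^2r^{1/2}$. Below that scale, $Z$ is forced to be at most $1/2$-dimensional, and on such sets the decay of $\widehat\sigma$ gives an essentially lossless $L^2$ estimate (compare \cite[Proposition 6.1]{shayya1}). If the wave has two transverse parts, the classical bilinear estimate then yields $\lambda^4\mu(Z)\lesssim r^{-1/2}$. If $r\geq R^{1/2}$, the tube condition yields $\lambda^2\mu(Z)\lesssim r^{1/2}$. The product of these two bounds gives $\mu(Z)\lesssim\lambda^{-3}$.

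The scales $\rho\leq R^{1/2}$ are handled by induction. Call an $(R/\rho)\times R$ rectangle heavy if it carries more than the fraction $\rho^{-1/2}$ of $\mu$. For wave packets that lie in no heavy rectangle, parabolic rescaling controls $\rho^{-1/2}m_\rho$. After a two-ends reduction, only about $\rho^{1/2}$ heavy rectangles pass through a point, and rescaling controls them as well. These two cases balance exactly at the exponent $1/3$ in (\ref{defD}).

The tools are standard: the bilinear estimate goes back to Fefferman \cite{feff}, the bush argument to Bourgain \cite{bourgain}, the two-ends induction to Wolff \cite{wolff} (it is also used in \cite{wu}), and the reduction to transverse waves is that of Bourgain and Guth \cite{bg}.

\section{Proof of Theorem \ref{main}}

Implicit constants are absolute unless we say otherwise. A {\it dyadic} number is one of $1,2,4,\ldots$.

\subsection{Rescaling}

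Given $\xi_0\in\R$, $0<\ell\leq1$ and $\kappa>0$, put
\[
\widetilde\gamma(s)=\frac{\gamma(\xi_0+\ell s)-\gamma(\xi_0)-\gamma'(\xi_0)\ell s}{\kappa\ell^2},\qquad
\widetilde f(s)=\ell^{1/2}f(\xi_0+\ell s).
\]
Let $\widetilde\mu$ be the image of $\mu$ under $\mathcal L(x,t)=(\ell(x+\gamma'(\xi_0)t),\kappa\ell^2t)$. Then $\|\widetilde f\|_2=\|f\|_2$, $\|\widetilde\mu\|=\|\mu\|$, and
\begin{equation}
\label{rescale}
|E_\gamma f(z)|=\ell^{1/2}|E_{\widetilde\gamma}\widetilde f(\mathcal Lz)|,\qquad[\widetilde\mu]\leq2\ell^{-1}[\mu].
\end{equation}
The last bound holds because the preimage of $\{|x-a-bt|\leq1\}$ has the form $\{|x-a'-b't|\leq1/\ell\}$. If $\ell=1$, then $[\widetilde\mu]=[\mu]$. If $\kappa=1$, the class $\mathcal P$ is preserved. Translating $\mu$ amounts to multiplying $f$ by a unimodular function. So in (\ref{defD}) we may assume that $\phi(0)=\phi'(0)=0$, that $f$ is supported in $[0,1]$, and that the slab is $\R\times[0,R]$. We write $E=E_\phi$.

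\begin{lemma}
\label{caps}
Suppose $\phi\in\mathcal P$, $\rho\geq1$, $f$ is supported in an interval of length $10/\rho$, and $\mu$ is supported in a slab of height $R$.
\begin{enumerate}
\item[(a)] If $R\leq\rho^2$, then $\int|Ef|^2d\mu\lesssim[\mu]\,\|f\|_2^2$.
\item[(b)] If $R\geq\rho^2$, then $\int|Ef|^2d\mu\lesssim D(R/\rho^2)\,(\|\mu\|/\rho)^{1/3}[\mu]^{2/3}\|f\|_2^2$.
\end{enumerate}
Also, $D(R)\lesssim R$ for $R\geq1$.
\end{lemma}

\begin{proof}
Split $f$ into ten pieces and apply (\ref{rescale}) with $\ell=1/\rho$ and $\kappa=1$. This proves (b), and reduces (a) to the normalized situation with $\rho=R=1$. There, Sobolev's inequality and Plancherel's theorem in $x$ give
\[
\int|Ef|^2d\mu\leq[\mu]\sum_{k\in\Z}\sup_{[k,k+1]\times[0,1]}|Ef|^2\lesssim[\mu]\sum_{|\alpha|\leq2}\|\partial^\alpha Ef\|_{L^2(\R\times[0,1])}^2\lesssim[\mu]\,\|f\|_2^2 .
\]
For the last assertion, apply (a) on slabs of height 1 and use $[\mu]\leq\|\mu\|$.
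\end{proof}

In Subsections 3.2--3.4 we fix the following data:
\begin{itemize}
\item a phase $\phi\in\mathcal P$ with $\phi(0)=\phi'(0)=0$;
\item a scale $R=N^2$, with $N\geq2$ dyadic;
\item a measure $\mu$ on $\R\times[0,R]$ with $[\mu]\leq1$ and $M=\|\mu\|\in(0,\infty)$;
\item a dyadic number $\rho_0\leq N$, and an integer $K$ with $C_0\log R\leq K\leq R$, where $C_0$ is a large absolute constant.
\end{itemize}
All the functions to which $E$ is applied are supported in $[-1,2]$. We put $e_z(\xi)=e(x\xi+t\phi(\xi))$. For every interval $J\subset[-2,3]$, van der Corput's lemma gives
\begin{equation}
\label{vdc}
\Big|\int_Je_z(\xi)\,d\xi\Big|\lesssim(1+|z|)^{-1/2}.
\end{equation}
(Use the first derivative test if $|x|\geq12|t|$, and the second derivative test otherwise.)

\subsection{The local mass}

Let $\omega(y)=(1+y^2)^{-1}$. For $\rho\geq1$, define
\[
m_\rho f(x,t)=\int|Ef(x+y,t)|^2\,\omega(y/\rho)\,dy .
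\]
Then $m_\rho f\leq m_{2\rho}f\leq4m_\rho f$, and $\int m_\rho f(x,t)dx=\pi\rho\|f\|_2^2$ for every $t$. Let $P_\rho(y)=(\pi\rho)^{-1}\omega(y/\rho)$ be the Poisson kernel. Let $\mu_\rho$ be the convolution of $\mu$ with $P_\rho$ in the $x$ variable, and $\mu_0=\mu$. This measure lives on the same slab as $\mu$, satisfies $[\mu_\rho]\leq1$, and
\begin{equation}
\label{poisson}
\int m_\rho f\,d\mu=\pi\rho\int|Ef|^2d\mu_\rho .
\end{equation}

\begin{lemma}
\label{props}
Suppose $\rho\geq1$.
\begin{enumerate}
\item[(a)] If $|z-z_0|\leq2\rho$, then $m_\rho f(z)\lesssim m_\rho f(z_0)$.
\item[(b)] If $Z\subset B(z_0,2\rho)$ is a Borel set, then
\[
\Big(\int_Z|Ef|\,d\mu\Big)^2\lesssim m_\rho f(z_0)\int_Z\int_Z\frac{d\mu(z)\,d\mu(z')}{(1+|z-z'|)^{1/2}} .
\]
\item[(c)] If $f=\sum_{j\in\Z}f_j$, with $f_j$ supported in $[(j-2)/\rho,(j+2)/\rho]$, then $m_\rho f\lesssim\sum_jm_\rho f_j$.
\item[(d)] If $\rho\geq N$, then $\int m_\rho f\,d\mu\lesssim\rho\|f\|_2^2$.
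\item[(e)] If $f_1$ and $f_2$ are supported in two intervals at distance at least $c>0$, then
\[
\int_{\R^2}m_\rho f_1(z)\,m_\rho f_2(z)\,dz\lesssim c^{-1}\rho^2\|f_1\|_2^2\|f_2\|_2^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) we translate so that $z_0=0$. Put $\|h\|_{(\rho)}^2=\|h\|_2^2+(2\pi\rho)^{-2}\|h'\|_2^2$. By Plancherel's theorem and duality,
\[
m_\rho f(z)^{1/2}=\sup\Big\{\Big|\int e_zfh\,d\xi\Big|:\|h\|_{(\rho)}\leq1\Big\}.
\]
Fix a smooth $\chi$ that is supported in $[-2,3]$ and equals 1 on $[-1,2]$, so that $f=\chi f$. For $|z|\leq2\rho$ we have $|(\chi e_z)'|\lesssim\rho$, and hence $\|\chi e_zh\|_{(\rho)}\lesssim\|h\|_{(\rho)}$. This proves (a).

For (b), choose a unimodular function $u$ with $uEf=|Ef|$. Then $\int_Z|Ef|d\mu=\int fh$, where $h=\chi\int_Ze_zu(z)d\mu(z)$. Both $h$ and $h'/\rho$ are sums of at most three terms of the form $a(\xi)\int_Ze_z(\xi)b(z)d\mu(z)$, with $|a|,|b|\lesssim1$ and $a$ supported in $[-2,3]$. Bound $a$ by a constant, expand the square, and use (\ref{vdc}). This shows that $\|h\|_{(\rho)}^2$ is at most a constant times the double integral in (b), as required.

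For (c), convolve $\omega$ with a non-negative, non-zero Schwartz function whose Fourier transform is supported in $[-1,1]$. The result $\omega^*$ is comparable to $\omega$. The functions $Ef_j(x+\cdot,t)$ and $Ef_k(x+\cdot,t)$ are orthogonal in $L^2(\omega^*(y/\rho)dy)$ when $|j-k|>5$, and (c) follows.

For (d), let $f_j=f\chi_{[j/N,(j+1)/N)}$. By the semigroup property of $P_\rho$, (\ref{poisson}), part (c), and Lemma \ref{caps}(a),
\[
\int m_\rho f\,d\mu=\frac\rho N\int m_Nf\,d\mu_{\rho-N}\lesssim\rho\sum_j\int|Ef_j|^2d\mu_\rho\lesssim\rho\|f\|_2^2 .
\]

For (e), the map $(\xi,\eta)\mapsto(\xi+\eta,\phi(\xi)+\phi(\eta))$ is injective on the product of the two intervals, and its Jacobian is at least $c$ in absolute value. So Plancherel's theorem gives $\|Ef_1Ef_2\|_2^2\leq c^{-1}\|f_1\|_2^2\|f_2\|_2^2$. Apply this to the functions $e(y_i\xi)f_i(\xi)$, and integrate against $\omega(y_1/\rho)\omega(y_2/\rho)\,dy_1dy_2$.
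\end{proof}

The next lemma is the lossless estimate below the stopping scale.

\begin{lemma}
\label{sparse}
Suppose $r\in[\rho_0,R]$ is dyadic, $\lambda>0$, and $Z$ is a Borel set on which $|Ef|\geq\lambda$ and
\begin{equation}
\label{slow}
m_\rho f\leq K^{-1}\lambda^2\rho^{1/2}\quad\mbox{for all dyadic }\rho\in[\rho_0,r].
\end{equation}
Then $\lambda^2\mu(Z\cap Q)\lesssim\rho_0^{1/2}\inf_Qm_rf$ for every square $Q$ of side $r$.
\end{lemma}

\begin{proof}
Let $n(\rho)=\rho^{-1/2}\sup_{z\in\R^2}\mu(Z\cap B(z,\rho))$, and let $\Sigma$ be the sum of $n(\rho)$ over all dyadic $\rho\leq r$. Since $[\mu]\leq1$, we have $n(\rho)\lesssim\rho^{1/2}$. In particular, $\Sigma$ is finite. A dyadic decomposition gives
\[
\int_{Z\cap B(z,4r)}(1+|z-z'|)^{-1/2}d\mu(z')\lesssim\Sigma
\]
for every $z$. So, by Lemma \ref{props}(b),
\begin{equation}
\label{boot}
\lambda^2\mu(Z\cap B(z_0,2\rho))\lesssim\Sigma\,m_\rho f(z_0)\qquad(z_0\in\R^2,\ 1\leq\rho\leq r).
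\end{equation}
A ball of radius $\rho$ that meets $Z$ lies in some $B(z_0,2\rho)$ with $z_0\in Z$. Hence (\ref{slow}) and (\ref{boot}) give $n(\rho)\lesssim\Sigma/K$ for dyadic $\rho\in[\rho_0,r]$. Therefore,
\[
\Sigma\lesssim\rho_0^{1/2}+K^{-1}(\log R)\,\Sigma .
\]
If $C_0$ is large enough, the last term can be absorbed, and $\Sigma\lesssim\rho_0^{1/2}$. Now apply (\ref{boot}) with $\rho=r$ and any $z_0\in Q$.
\end{proof}

\subsection{The bilinear estimate}

Define the maximal function
\[
\mathcal Mf(z)=\max\big\{\rho^{-1/2}m_\rho f(z):\rho\in[\rho_0,N]\mbox{ dyadic}\big\}.
\]

\begin{prop}
\label{bilinear}
Suppose $f_1$ and $f_2$ are supported in two intervals at distance at least $c>0$. Then, with an implicit constant that depends only on $c$,
\[
\int\min_i|Ef_i|^2d\mu\lesssim K^3\rho_0M^{1/3}\max_i\|f_i\|_2^2+K\sum_{i=1}^2\int\mathcal Mf_i\,d\mu .
\]
\end{prop}

\begin{proof}
Normalize $\max_i\|f_i\|_2=1$ and let $F=\min_i|Ef_i|$, so that $F\leq\sqrt3$. Let $Y$ be the set where $F^2\geq4K\max_i\mathcal Mf_i$. The integral of $F^2$ off $Y$ is bounded by the last term in the proposition. The integral over $\{F<M^{-1/3}\}$ is at most $M^{1/3}$. So it is enough to show that the sets $Y_\lambda=Y\cap\{\lambda\leq F<2\lambda\}$ satisfy
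\begin{equation}
\label{weak}
\mu(Y_\lambda)\lesssim K^3\rho_0\lambda^{-3}\qquad(0<\lambda\leq\sqrt3),
\end{equation}
and then to sum $\lambda^2\mu(Y_\lambda)$ over $\lambda=2^kM^{-1/3}$, $k\geq0$.

For $z\in Y_\lambda$, let $r_i(z)$ be the largest dyadic $r\leq R$ such that $f_i$ satisfies (\ref{slow}) at $z$. The definition of $Y$ guarantees that $r_i(z)\geq N$. There are $O(K^2)$ possible pairs $(r_1,r_2)$. Fix one, with $r_1\leq r_2$ say, and let $Z$ be the corresponding part of $Y_\lambda$. We must show that $\mu(Z)\lesssim K\rho_0\lambda^{-3}$. Tile the slab by squares $Q$ of side $r_2$. By Lemma \ref{sparse},
\begin{equation}
\label{onQ}
\lambda^2\mu(Z\cap Q)\lesssim\rho_0^{1/2}\inf_Qm_{r_2}f_2 .
\end{equation}

If $r_2=R$, summing over $Q$ gives
\[
\lambda^2\mu(Z)\lesssim\rho_0^{1/2}R^{-2}\int_{\R\times[0,R]}m_Rf_2(z)\,dz\lesssim\rho_0^{1/2},
\]
which suffices because $\lambda\lesssim1$.

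If $r_2<R$, then $r_1<R$, and the maximality of $r_1$ gives
\begin{equation}
\label{stopped}
m_{r_2}f_1\geq m_{r_1}f_1\geq\tfrac14m_{2r_1}f_1\gtrsim K^{-1}\lambda^2r_1^{1/2}\quad\mbox{on }Z .
\end{equation}
We use this twice. First, since $r_1\geq N$, Lemma \ref{props}(d) at scale $r_1$ gives
\begin{equation}
\label{first}
\lambda^2\mu(Z)\lesssim Kr_1^{1/2}.
\end{equation}
Second, by Lemma \ref{props}(a), the lower bound (\ref{stopped}) for $m_{r_2}f_1$ persists on each $Q$ that meets $Z$. Multiply it by (\ref{onQ}), sum over these $Q$, and use Lemma \ref{props}(e):
\begin{equation}
\label{second}
\lambda^4r_1^{1/2}\mu(Z)\lesssim K\rho_0^{1/2}r_2^{-2}\int m_{r_2}f_1(z)\,m_{r_2}f_2(z)\,dz\lesssim K\rho_0^{1/2}.
\end{equation}
The product of (\ref{first}) and (\ref{second}) gives $\lambda^6\mu(Z)^2\lesssim K^2\rho_0^{1/2}$. This proves (\ref{weak}).
\end{proof}

\subsection{Light and heavy wave packets}

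We now split $f$ into a part whose maximal function can be bounded by induction, and a part whose extension can be bounded by induction.

\begin{prop}
\label{split}
Suppose $f$ is supported in an interval $J\subset[0,1]$ and $\|f\|_2\leq1$. Then $f=f^\flat+f^\sharp$, where both terms are supported within $2/N$ of $J$, $\|f^\flat\|_2\lesssim1$, and
\begin{align}
\int\mathcal Mf^\flat\,d\mu&\lesssim(\log R)\,D(R/\rho_0^2)\,M^{1/3},\label{light}\\
\int|Ef^\sharp|^2d\mu&\lesssim(\log R)\big(D(R/K)+K^2D(R/\rho_0^2)\big)M^{1/3}.\label{heavy}
\end{align}
\end{prop}

\begin{proof}
{\it Wave packets.} Fix a real $\psi\in C_0^\infty((-1,1))$ with $\sum_{j\in\Z}\psi(\xi-j)^2=1$. For $p=(y,\zeta)\in(N/2)\Z\times N^{-1}\Z$, put
\[
\psi_p(\xi)=N^{1/2}\psi(N(\xi-\zeta))\,e(-y\xi),\qquad c_p=\tfrac12\langle f,\psi_p\rangle .
\]
Expanding each $\psi(N(\xi-\zeta))f(\xi)$ in a Fourier series on $[\zeta-1/N,\zeta+1/N]$, we get $f=\sum_pc_p\psi_p$ and $\sum_p|c_p|^2\leq1$. Only packets supported within $2/N$ of $J$ have $c_p\neq0$. For a set $A$ of indices, write
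\[
f_A=\sum_{p\in A}c_p\psi_p,\qquad\|A\|=\sum_{p\in A}|c_p|^2 .
\]
By orthogonality of the exponentials and bounded overlap of the intervals,
\begin{equation}
\label{bessel}
\|f_A\|_2^2\lesssim\|A\|.
\end{equation}
The same bound holds for arbitrary coefficients, and with $\psi'$ or $\psi''$ in place of $\psi$.

For dyadic $\rho\in[\rho_0,N]$, a {\it $\rho$-cell} is a set
\[
U=[y_U,y_U+R/\rho)\times[\xi_U,\xi_U+1/\rho),\qquad y_U\in(R/\rho)\Z,\quad\xi_U\in\rho^{-1}\Z .
\]
We attach to it
\[
X_U(x,t)=\frac{x-y_U+t\phi'(\xi_U)}{R/\rho},\qquad W_U=\omega(X_U),\qquad M_U=\int W_U\,d\mu .
\]
We claim that if $A\subset U$, and $\nu$ is a finite measure on $\R\times[0,R]$ with $[\nu]\leq1$, then
\begin{equation}
\label{cell}
\int|Ef_A|^2\,W_U^{-1}d\nu\lesssim D(R/\rho_0^2)\Big(\frac1\rho\int W_U\,d\nu\Big)^{1/3}\|A\| .
\end{equation}

To prove this, let $s=R/\rho$, $G(\xi)=e(y_U\xi)f_A(\xi)$, and $\Phi(\xi)=\phi(\xi)-\phi'(\xi_U)\xi$. The function $G$ is supported in $|\xi-\xi_U|\leq2/\rho$, and there $R|\Phi'|\lesssim s$ and $R|\Phi''|\lesssim s^2$. Since $N\leq s$, and $|y-y_U|\leq s$ for $(y,\zeta)\in A$, (\ref{bessel}) gives $\|G^{(i)}\|_2^2\lesssim s^{2i}\|A\|$ for $i=0,1,2$. Two integrations by parts give
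\[
(1+X_U^2)Ef_A=\int e(sX_U\xi)\Big(1-\frac{\partial_\xi^2}{(2\pi s)^2}\Big)\big(e(t\Phi)G\big)\,d\xi=\sum_{k=0}^2(t/R)^kEh_k .
\]
Here the $h_k$ do not depend on $z$, and $|h_k|\lesssim|G|+s^{-1}|G'|+s^{-2}|G''|$. So $\|h_k\|_2^2\lesssim\|A\|$, and the left side of (\ref{cell}) is at most $3\sum_k\int|Eh_k|^2W_Ud\nu$. Lemma \ref{caps}(b), applied to the measure $W_Ud\nu$, now gives (\ref{cell}).

\smallskip

{\it The decomposition.} Call a $\rho$-cell {\it heavy} if $M_U>\rho^{-1/2}M$, and {\it light} otherwise. Let $A^\flat$ be the set of indices whose $\rho$-cell is light for every dyadic $\rho\in[\rho_0,N]$. Let $A_\rho$ be the set of indices for which $\rho$ is the smallest such scale with a heavy cell. We take $f^\flat=f_{A^\flat}$ and $f^\sharp=\sum_\rho f_{A_\rho}$. By (\ref{bessel}), $\|f^\flat\|_2\lesssim1$.

\smallskip

{\it Proof of {\rm (\ref{light})}.} Fix $\rho$, and group the $\rho$-cells according to $\xi_U$. Within each group, $\sum_UW_U\lesssim1$. Apply Lemma \ref{props}(c) to the groups, then (\ref{poisson}), and then Cauchy-Schwarz within each group. This gives
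\[
\rho^{-1/2}\int m_\rho f^\flat\,d\mu\lesssim\rho^{1/2}\sum_{U\ {\rm light}}\int|Ef_{A^\flat\cap U}|^2\,W_U^{-1}d\mu_\rho .
\]
Since $\rho\leq s=R/\rho$, we have $P_s*P_\rho=P_{s+\rho}\leq2P_s$. So $\int W_Ud\mu_\rho\leq2M_U\leq2\rho^{-1/2}M$ for light $U$. By (\ref{cell}), the right side above is at most a constant times
\[
\rho^{1/2}D(R/\rho_0^2)\,(\rho^{-3/2}M)^{1/3}=D(R/\rho_0^2)\,M^{1/3}.
\]
Summing over the $O(\log R)$ values of $\rho$ gives (\ref{light}).

\smallskip

{\it Proof of {\rm (\ref{heavy})}.} The sets $A_\rho$ are disjoint, so by Cauchy-Schwarz it is enough to show, for each $\rho$, that
\begin{equation}
\label{onescale}
\int|Ef_{A_\rho}|^2d\mu\lesssim\big(D(R/K)+K^2D(R/\rho_0^2)\big)M^{1/3}\|A_\rho\| .
\end{equation}
Partition $[0,R]$ into consecutive intervals $I_1,\ldots,I_K$ of length $R/K$, and let $\mu^j$ be the restriction of $\mu$ to $\R\times I_j$. For each heavy $\rho$-cell $U$, choose $j(U)$ with $\int W_Ud\mu^{j(U)}\geq M_U/K$. Say that a heavy cell $U$ is {\it near} $j$ if $|j(U)-j|\leq1$, and {\it far} from $j$ otherwise. With $g_U=f_{A_\rho\cap U}$, we have for each $j$
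\[
f_{A_\rho}=\sum_{U\ {\rm near}\ j}g_U+\sum_{U\ {\rm far\ from}\ j}g_U .
\]
Each $U$ is near at most three values of $j$. So Lemma \ref{caps}(b) (with $\rho=1$) and (\ref{bessel}) give
\[
\sum_j\int\Big|\sum_{U\ {\rm near}\ j}Eg_U\Big|^2d\mu^j\lesssim D(R/K)\,M^{1/3}\|A_\rho\| .
\]

For the far cells, let $z=(x,t)$ and $z'=(x',t')$ satisfy $|t-t'|\geq R/K$. Summing first over $y_U$, by means of $\sum_{k\in\Z}\omega(a-k)\omega(a'-k)\lesssim\omega(a-a')$, we get
\[
\sum_UW_U(z)W_U(z')\lesssim\sum_{\xi\in\rho^{-1}\Z}\omega\Big(\frac{x-x'+(t-t')\phi'(\xi)}{R/\rho}\Big)\lesssim K .
\]
The last step holds because $\phi''\geq1$ makes the arguments of $\omega$ be $1/K$-separated. Hence, for $z\in\R\times I_j$,
\[
\sum_{U\ {\rm far\ from}\ j}M_UW_U(z)\leq K\int_{|t'-t|\geq R/K}\sum_UW_U(z)W_U(z')\,d\mu(z')\lesssim K^2M .
\]
By Cauchy-Schwarz and (\ref{cell}),
\begin{align*}
\sum_j\int\Big|\sum_{U\ {\rm far\ from}\ j}Eg_U\Big|^2d\mu^j
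&\lesssim K^2M\sum_{U\ {\rm heavy}}M_U^{-1}\int|Eg_U|^2\,W_U^{-1}d\mu\\
&\lesssim K^2D(R/\rho_0^2)\sum_{U\ {\rm heavy}}M\rho^{-1/3}M_U^{-2/3}\,\|A_\rho\cap U\| .
\end{align*}
For heavy $U$ we have $M\rho^{-1/3}M_U^{-2/3}\leq M^{1/3}$. This proves (\ref{onescale}).
\end{proof}

\subsection{Proof of Theorem \ref{mass}}

Let $H$ be an absolute integer constant, to be chosen shortly. Let $\phi$, $R$, $\mu$, $\rho_0$, $K$ be as above, with $[\mu]=1$ and $N\geq8H$. Let $f$ be supported in $[0,1]$, with $\|f\|_2=1$. Partition $[0,1]$ into $H$ equal consecutive intervals, and let $f_1,\ldots,f_H$ be the restrictions of $f$ to them. At each point, separate the largest $|Ef_i|$ and its two neighbors from the other terms. This gives
\[
|Ef|^2\leq18\sum_i|Ef_i|^2+2H^2\sum_{|i-j|\geq2}\min(|Ef_i|,|Ef_j|)^2 .
\]
By Lemma \ref{caps}(b), the first term has $\mu$-integral at most $CH^{-1/3}D(R)M^{1/3}$, with $C$ independent of $H$. Fix $H$ so that $CH^{-1/3}\leq1/2$.

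In the second term, decompose each $f_i$ by Proposition \ref{split}, and use
\[
\min(|Ef_i|,|Ef_j|)\leq\min(|Ef_i^\flat|,|Ef_j^\flat|)+|Ef_i^\sharp|+|Ef_j^\sharp| .
\]
Proposition \ref{bilinear} applies to $f_i^\flat$ and $f_j^\flat$ with $c=1/(2H)$. Combine it with (\ref{light}) and (\ref{heavy}), divide by $M^{1/3}$, and take the supremum over $\phi$, $f$ and $\mu$. Since $D(R)$ is finite, the term $D(R)/2$ can be absorbed, and we arrive at
\begin{equation}
\label{recursion}
D(R)\lesssim K^3\rho_0+(\log R)\,D(R/K)+K^3D(R/\rho_0^2).
\end{equation}

Let $\beta$ be the infimum of all $b\geq0$ with $D(R)=O(R^b)$. By Lemma \ref{caps}, $\beta\leq1$. Suppose $\beta>0$. When $R$ is a large power of 4, we may take $\rho_0\sim R^{\beta/4}$ and $K\sim R^{\beta^2/12}$ in (\ref{recursion}). For every $\epsilon>0$, this gives
\[
D(R)\leq C_\epsilon R^\epsilon\big(R^{\beta/2}+R^{\beta-\beta^3/12}+R^{\beta-\beta^2/4}\big).
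\]
Since $D$ is non-decreasing, such a bound then holds for all $R\geq1$. This contradicts the definition of $\beta$. Therefore, $\beta=0$. \qed

\subsection{The Mizohata-Takeuchi estimate (\ref{mt})}

Let $\phi\in\mathcal P$ with $\phi(0)=\phi'(0)=0$, let $f$ be supported in $[0,1]$ with $\|f\|_2=1$, and let $\mu$ be any finite measure on $\R^2$ with $[\mu]\leq1$. Then $|Ef|\leq1$. For $0<\lambda<1$ and $R\geq1$, put
\[
G=\{|Ef|>\lambda\},\qquad G_k=G\cap\big(\R\times[kR,(k+1)R)\big).
\]
Let $k$ run over the even integers or over the odd integers, chosen so that $m=\sum_k\mu(G_k)\geq\mu(G)/2$. Define $h_k\in L^2([0,1])$ by
\[
h_k(\xi)=\int_{G_k}e_z(\xi)\,\frac{\overline{Ef(z)}}{|Ef(z)|}\,d\mu(z).
\]
By duality, Cauchy-Schwarz and (\ref{defD}), $\|h_k\|_2^2\leq D(R)\mu(G_k)^{4/3}$. By (\ref{vdc}), $|\langle h_k,h_l\rangle|\leq CR^{-1/2}\mu(G_k)\mu(G_l)$ for $k\neq l$, where we may take $C\geq1$. Since $\lambda m\leq\int f\sum_kh_k$, it follows that
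\[
\lambda^2m^2\leq\Big\|\sum_kh_k\Big\|_2^2\leq D(R)\,m^{4/3}+CR^{-1/2}m^2 .
\]
Choose $R=4C^2\lambda^{-4}$, so that the last term is half of the left side. By Theorem \ref{mass},
\[
\mu(G)\lesssim D(R)^{3/2}\lambda^{-3}\leq C_\epsilon'\,\lambda^{-3-6\epsilon}.
\]
Given $q>3$, take $6\epsilon<q-3$ and integrate against $q\lambda^{q-1}d\lambda$ over $(0,1)$. Removing the normalizations, we get
\begin{equation}
\label{model}
\int|E_\phi f|^qd\mu\leq C_q\,[\mu]\,\|f\|_2^q .
\end{equation}

Now let $\kappa\leq\gamma''\leq2\kappa$ on $[\xi_0,\xi_0+\ell]$. The function $\widetilde\gamma$ of Subsection 3.1 extends from $[0,1]$ to a member of $\mathcal P$. So (\ref{rescale}) and (\ref{model}) give
\[
\int|E_\gamma f|^qd\mu\leq2C_q\,\ell^{(q-2)/2}[\mu]\,\|f\|_2^q .
\]
Take $d\mu=\chi_{B(0,n)}w\,dz$, for which $[\mu]\leq2\sup_Tw(T)$, and let $n\to\infty$. This proves the second part of Theorem \ref{main}; an interval that is not closed is exhausted by closed ones. A compact $C^2$ curve with nowhere vanishing curvature is a finite union of rotated graphs of this kind, on each of which arc length is comparable to $d\xi$. So the first part follows as well. \qed

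\section{Proof of Theorem \ref{sharp}}

For a $C^1$ function $\gamma$ on a compact interval $J$ of length at most 1, let
\[
\mathcal C_q(\gamma)=\sup\frac{\int|E_\gamma f|^qd\mu}{(\sup_T\mu(T))\,\|f\|_2^q},
\]
where $f\in L^2(J)$ and the finitely supported measure $\mu$ are non-zero. Since $|E_\gamma f|\leq\|f\|_2$, this quantity is non-increasing in $q$. If (\ref{mt}) holds for arc length on the graph of $\gamma$, then $\mathcal C_q(\gamma)<\infty$. Indeed, we can spread each point mass over a small disc, which at most doubles $\sup_T\mu(T)$, and let the radius tend to zero.

\subsection{The example at one scale}

The plan is that of Cairo and Zhang \cite{cz}: place $\mu$ on a random projection of a lattice of high rank, and bend the curve through frequencies that resonate with it. We add random shifts, which make the resonances pairwise independent and shorten the counting.

\begin{prop}
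\label{example}
Suppose $2\leq q<3$, $0<\delta\leq1$ and $\Lambda>0$. Then there is a function $b\in C_0^\infty((0,1))$, with $|b''|\leq\delta$, such that $\phi(\xi)=\xi^2/2+b(\xi)$, $0\leq\xi\leq1$, satisfies $\mathcal C_q(\phi)\geq\Lambda$.
\end{prop}

\begin{proof}
Since $q<3$, we can fix an integer $h\geq2$ such that, with $d=h^2$,
\[
\tau=d-(h+1)-\frac q2-\frac{q(d+h)}3>0 .
\]
Constants in this proof may depend on $h$ and $\delta$. Let $L$ be a large integer, $P=L^{d+h}$, and $n=\lfloor P^{1/3}\rfloor$. Choose $v_1,\ldots,v_d\in[0,P]^2$ and $\theta_1,\ldots,\theta_d\in[0,1]$ independently and uniformly at random. For $a\in\Z^d$, let $z_a=\sum_ia_iv_i$. Let $\mu$ be the sum of the unit masses at the points $z_a$, $a\in\{1,\ldots,L\}^d$.

\smallskip

{\it Tubes.} Suppose $\mu(T)>L^{h+1}$ for some 1-tube $T$. An affine subspace of dimension $h+1$ contains at most $L^{h+1}$ points of $\{1,\ldots,L\}^d$, because some $h+1$ coordinates determine its points. So, taking differences, we find $k=h+2$ linearly independent vectors $a^1,\ldots,a^k\in\Z^d\cap[-L,L]^d$ and a unit vector $u$ with $|u\cdot z_{a^l}|\leq1$ for all $l$. At the price of replacing 1 by 2, we may take $u$ from a fixed set of $O(LP)$ unit vectors.

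For fixed $u$, the variables $u\cdot v_i$ are independent and have densities $O(1/P)$. The matrix with rows $a^l$ has a $k\times k$ minor that is a non-zero integer. Conditioning on the other $d-k$ variables, we see that the $k$ inequalities hold together with probability $O(P^{-k})$. The union bound gives a total probability $O(LP\cdot L^{dk}P^{-k})=O(L^{1-h})$. So, with probability tending to 1 as $L\to\infty$,
\begin{equation}
\label{thin}
\sup_T\mu(T)\leq L^{h+1}.
\end{equation}

\smallskip

{\it Frequencies.} Call $p\in P^{-1}\Z^2$ {\it resonant} if ${\rm dist}(p\cdot v_i+\theta_i,\Z)\leq1/(100dL)$ for all $i$. This event has probability $(50dL)^{-d}$. For distinct $p,p'\in P^{-1}\Z^2$, the variable $(p-p')\cdot v_i$ is uniform modulo 1, so the pair $(p\cdot v_i+\theta_i,\,p'\cdot v_i+\theta_i)$ is uniform on $(\R/\Z)^2$. Hence the events are pairwise independent.

Let $c_1>0$ be a small constant. For $1\leq j<n$, the region
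\[
\Omega_j=\{(\xi,\eta):|\xi-j/n|\leq1/(4n),\ |\eta-\xi^2/2|\leq c_1n^{-2}\}
\]
contains $\gtrsim P^2/n^3\geq P$ points of $P^{-1}\Z^2$. The expected number of resonant points in it is therefore $\gtrsim L^h$. By Chebyshev's inequality, it has none with probability $O(L^{-h})$. By Markov's inequality, with probability tending to 1, at least half of the regions $\Omega_j$ contain a resonant point.

\smallskip

{\it The curve.} Fix an outcome for which this and (\ref{thin}) both hold, and pick one resonant point $(\xi_j,\eta_j)$ from each of these regions. Take $\chi\in C_0^\infty((-1,1))$ with $\chi(0)=1$, and let
\[
b(\xi)=\sum_j(\eta_j-\xi_j^2/2)\,\chi(4n(\xi-\xi_j)).
\]
The terms have disjoint supports in $(0,1)$. So $\phi(\xi_j)=\eta_j$, and $|b''|\leq\delta$ if $c_1$ is small enough.

Let $f$ be the indicator of the union of the intervals $|\xi-\xi_j|\leq c_2/(LP)$. Then $\|f\|_2^2\sim n/(LP)\sim L^{-1-2(d+h)/3}$. For $a\in\{1,\ldots,L\}^d$ we have $|z_a|\leq2dLP$. So, if $c_2$ is small, $z_a\cdot(\xi,\phi(\xi))+\sum_ia_i\theta_i$ is within $1/50$ of an integer for all $\xi$ in the support of $f$. Thus $|E_\phi f(z_a)|\geq\frac12\|f\|_2^2$, and
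\[
\mathcal C_q(\phi)\gtrsim L^{d-(h+1)}\|f\|_2^q\sim L^\tau .
\]
This exceeds $\Lambda$ when $L$ is large.
\end{proof}

\subsection{The two curves}

For $k\geq1$, let $\ell_k=2^{-k-1}$ and $J_k=[2^{-k},2^{-k}+\ell_k]$. Let $b_k$ be given by Proposition \ref{example} with $q=q_k=3-1/k$, $\delta=1/(4k)$ and $\Lambda=k\ell_k^{-3/2}$. Fix a smooth non-decreasing function $\vartheta$ on $\R$ with $\vartheta(s)=0$ for $s\leq0$, $\vartheta(s)=1$ for $s\geq1$, and $\vartheta(s)=\exp(-s^{-1/3})$ for small $s>0$.

Given positive numbers $1\geq\kappa_1\geq\kappa_2\geq\cdots$, define $\gamma$ on $[0,3/4]$ by $\gamma(0)=\gamma'(0)=0$ and
\[
\gamma''(\xi)=\left\{
\begin{array}{ll}
\kappa_k\big(1+b_k''((\xi-2^{-k})/\ell_k)\big)&\mbox{ on $J_k$,}\\[2pt]
\kappa_{k+1}+(\kappa_k-\kappa_{k+1})\,\vartheta(2^{k+2}\xi-3)&\mbox{ between $J_{k+1}$ and $J_k$.}
\end{array}\right.
\]
Then $\gamma''$ is smooth and positive on $(0,3/4]$, and $0\leq\gamma'\leq1$. If $\kappa_k=1$ for all $k$, then $\gamma''(\xi)\to1$ as $\xi\to0$, and the graph is in class (i). If $\kappa_k\to0$ fast enough, then $\gamma''$ and all its derivatives tend to 0 as $\xi\to0$, and the graph is in class (ii).

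In both cases, $\gamma''$ varies by a factor of at most 2 on $J_k$. The interval $(0,1)$ splits into intervals of lengths $O(j^{-4})$, $j\geq1$, on each of which $\vartheta$ varies by a factor of at most 2. So the gap between $J_{k+1}$ and $J_k$ splits into intervals of lengths $O(2^{-k}j^{-4})$ on which the same is true of $\gamma''$. The cube roots of all these lengths have a finite sum. By Corollary \ref{flat}, (\ref{mt}) holds for $q>3$.

Finally, apply (\ref{rescale}) with $\xi_0=2^{-k}$, $\ell=\ell_k$ and $\kappa=\kappa_k$. Then $\widetilde\gamma(s)=s^2/2+b_k(s)$ on $[0,1]$. The map $\mathcal L$ is invertible and has norm at most 1, so it sends every 1-tube into a 1-tube. Pulling a measure back by $\mathcal L$ therefore does not increase $\sup_T\mu(T)$, and
\[
\mathcal C_{q_k}(\gamma)\geq\ell_k^{q_k/2}\,\mathcal C_{q_k}(\widetilde\gamma)\geq k .
\]
If $q<3$, then $\mathcal C_q(\gamma)\geq\mathcal C_{q_k}(\gamma)\geq k$ for all large $k$. Hence (\ref{mt}) fails. \qed

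\end{document}
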